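\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
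\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\spe}{{\rm sp}}
\newcommand{\divv}{{\rm div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Car}{{\mathsf C}}
\newcommand{\et}{{\textnormal{\'et}}}
\newcommand{\zar}{{\rm zar}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Chow groups modulo $p$ of ordinary varieties]{Chow groups modulo $p$ of ordinary varieties via Cartier operator and specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
For every prime $p$, we construct an ordinary smooth projective threefold $X$ over an algebraically closed field of characteristic $p$ such that $\CH^2(X)/p$ is infinite. When $p$ is odd, the generic principally polarized abelian threefold has this property. This extends the theorems of Schoen, Rosenschon--Srinivas and Totaro on complex varieties to the case where the prime equals the characteristic. The proof specializes cycles to a non-ordinary fiber and evaluates them there by means of the Cartier operator.

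It follows that the cycle class map to logarithmic Hodge--Witt cohomology modulo $p$ can have infinite kernel. It also follows that an ordinary variety can have infinite third unramified cohomology modulo $p$, and infinite $p$-torsion in codimension three.
\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}

\subsection{Background}\label{sec:Background}
Let $X$ be a smooth projective variety over an algebraically closed field and let $\ell$ be a prime. The group $\CH^i(X)/\ell$ is finite for divisors and for zero-cycles. Schoen \cite{Schoen-mod} discovered that it can be infinite for $i = 2$ when $X$ is a complex abelian threefold and $\ell \equiv 1 \bmod 3$. For the very general principally polarized complex abelian threefold, Rosenschon--Srinivas \cite{RS} proved infiniteness for almost all $\ell$, and Totaro \cite{Totaro} proved it for all $\ell$. Further examples and applications were given by Diaz \cite{Diaz} and Schreieder \cite{Schreieder}. These results rest on a theorem of Bloch--Esnault \cite{BE}, whose proof uses $\ell$-adic Hodge theory over an $\ell$-adic field.

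Suppose now that the base field has characteristic $p > 0$ and that $\ell = p$. The target of the cycle class map is then logarithmic Hodge--Witt cohomology (cf. \cite{GS-AJ}):
\begin{equation}\label{eqn:cycle}
\cl^i_X \colon \CH^i(X)/p \to H^i_\et(X, \Omega^i_{X,\log}).
\end{equation}
This target can be infinite, since it can contain the points of a unipotent group \cite{IR}. It is finite when $X$ is \emph{ordinary}, that is, when $H^j(X, d\Omega^{i}_X) = 0$ for all $i$ and $j$. The $p$-torsion of $\CH^2(X)$ is then finite as well (cf. \cite{GS-AJ}, \cite{Joshi} and Lemma~\ref{lem:ordinary}).

The finiteness problem at the characteristic therefore takes the following form. Is the kernel of \eqref{eqn:cycle} always finite? In particular, is $\CH^i(X)/p$ finite when $X$ is ordinary? For ordinary $X$ and $i = 2$, this is equivalent to the finiteness of the unramified cohomology
\[
H^3_\nr(X, {\Z}/p(2)) := H^0_\zar(X, R^1\epsilon_*\Omega^2_{X,\log}),
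\]
where $\epsilon$ is the projection from the \'etale site to the Zariski site. To our knowledge, these questions have remained open. We answer them in the negative for every $p$.

\subsection{Ordinary threefolds with infinite Chow groups}\label{sec:Results}
By a \emph{Weierstrass K3 surface} we mean a smooth projective surface over $\P^1$ given by
\begin{equation}\label{eqn:Weierstrass}
y^2 + a_1(t)xy + a_3(t)y = x^3 + a_2(t)x^2 + a_4(t)x + a_6(t), \qquad \deg a_i \le 2i.
\end{equation}
The \emph{generic} member of an irreducible family means its geometric generic fiber, or any base change of that fiber to a larger algebraically closed field.

\begin{thm}\label{thm:Main-1}
Let $p$ be any prime and let $E_0$ be an ordinary elliptic curve over $\ov{\F}_p$. Let $S$ be the generic Weierstrass K3 surface in characteristic $p$. Then $X = S \times E_0$ is ordinary, and the groups
\[
\CH^2(X)/p, \qquad \Ker(\cl^2_X), \qquad H^3_\nr(X, {\Z}/p(2))
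\]
are infinite. The same holds for a suitable Weierstrass K3 surface over $\ov{\F_p(s)}$.
\end{thm}

The next result is the analogue of Totaro's theorem at the characteristic.

\begin{thm}\label{thm:Main-2}
Let $p$ be odd and let $X$ be one of the following abelian threefolds over an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item The generic principally polarized abelian threefold.
\item A product $E_0 \times E_1 \times E_1$ of elliptic curves, where $E_0$ is ordinary and defined over $\ov{\F}_p$, and $j(E_1)$ is transcendental over $\F_p$.
\end{enumerate}
Then $X$ is ordinary, and the three groups of Theorem~\ref{thm:Main-1} are infinite.
\end{thm}

\begin{remk}\label{remk:Scope}
We add some comments on the scope of these theorems.
\begin{enumerate}
\item A transcendental parameter is necessary in Theorem~\ref{thm:Main-2}. For an abelian threefold $A$ over $\ov{\F}_p$, the group $\CH^2(A)$ has finite rank by Soul\'e \cite{Soule}. If $A$ is ordinary, then $\CH^2(A)[p]$ is finite, and hence so is $\CH^2(A)/p$.
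\item We do not prove Theorem~\ref{thm:Main-2} for $p = 2$. We also do not know whether an ordinary variety over $\ov{\F}_p$ can have an infinite Chow group modulo $p$.
\item Theorems~\ref{thm:K3} and~\ref{thm:Abelian}, from which we deduce the above results, also hold in mixed characteristic. The second of them gives a proof of Totaro's theorem for odd primes that does not use \cite{BE}.
\item Rational Griffiths groups of generic abelian varieties were studied by Nori \cite{Nori} and, also in positive characteristic, by Fakhruddin \cite{Fakhruddin}. Infinite rank does not imply infiniteness modulo $p$, because the cycles could be divisible.
\end{enumerate}
\end{remk}

\subsection{Cycles of higher codimension}\label{sec:Higher}
Theorem~\ref{thm:Main-1} has the following consequences. The range of $i$ in the first part is optimal, and so is the codimension in the second part.

\begin{cor}\label{cor:Main-3}
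Let $p$ be any prime. Over a suitable algebraically closed field of characteristic $p$, the following varieties exist.
\begin{enumerate}
\item For each $d \ge 3$, an ordinary smooth projective variety $Y$ of dimension $d$ such that $\Ker(\cl^i_Y)$ is infinite for all $2 \le i \le d-1$.
\item An ordinary smooth projective fourfold $Y$ such that $\CH^3(Y)[p]$ is infinite.
\end{enumerate}
\end{cor}

\subsection{Layout of the paper}\label{sec:Layout}
Logarithmic Hodge--Witt cohomology is not locally constant in smooth proper families. We exploit this by separating cycles on an ordinary variety after specializing them to a non-ordinary one.

In \S~\ref{sec:Invariant}, we attach a homomorphism $\tau \colon \CH_1 \to \ov{\F}_p$ to a global section $\xi$ of $\Omega^1/d\sO$ and a class in $H^1(\sO)$. The key step is Lemma~\ref{lem:derivative}. It shows that on an elliptic surface with $d\xi \neq 0$, the restriction of $\xi$ to the fibers defines a nonconstant function on the base. This computation plays the role of the infinitesimal invariant of a normal function (cf. \cite{CP}).

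In \S~\ref{sec:Surfaces}, we construct such an elliptic surface in each characteristic. For odd $p$, the section $\xi$ is modeled on Raynaud's pairing of locally exact differentials \cite{Raynaud}.

In \S~\ref{sec:Specialization}, we lift infinitely many curves, with distinct values of $\tau$, to a deformation of the special fiber. The idea of moving cycles by isogenies is due to Nori \cite{Nori}. Genus three curves with an action of $({\Z}/2)^2$ were used to study triple products of elliptic curves by Buhler--Schoen--Top \cite{BST}.

We prove the results stated above in \S~\ref{sec:Ordinary}. The passage from cycles modulo $p$ to torsion cycles follows Schoen \cite{Schoen-prod}.

\subsection{Notation}\label{sec:Notn}
We fix a prime $p$ and write $k = \ov{\F}_p$. For a smooth scheme $X$ over a perfect field of characteristic $p$, we let $B^i_X \subset Z^i_X \subset \Omega^i_X$ be the sheaves of exact and closed forms, and $\Car \colon Z^i_X \to \Omega^i_X$ the Cartier operator. It is $p^{-1}$-linear and surjective, and its kernel is $B^i_X$. It commutes with pull-back and fixes logarithmic forms (cf. \cite[Chap.~0, \S~2]{Illusie}). We write $\langle -, - \rangle$ for Serre duality pairings. For an abelian group $M$, the kernel and cokernel of multiplication by $n$ are denoted by $M[n]$ and $M/n$.

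We use the following standard facts (cf. \cite[\S~7]{BK}, \cite{IR}, \cite{Ekedahl}). An abelian variety is ordinary if and only if its $p$-rank is maximal. A K3 surface is ordinary if and only if Frobenius is nonzero on $H^2(\sO)$, or equivalently $\Car$ is nonzero on $H^0(\Omega^2)$. Projective spaces are ordinary, and so are products of ordinary varieties.

\section{One-cycles and the Cartier operator}\label{sec:Invariant}
This section defines the invariant $\tau$ and studies its variation in a family of elliptic curves. All schemes in this section are over $k$.

\subsection{Definition of the invariant}\label{sec:Definition}
For a smooth scheme $X$, we let $\sQ_X = \Omega^1_X/B^1_X$. Sections of $\sQ_X$ can be pulled back along morphisms of smooth schemes, and exterior differentiation induces a map $d \colon \sQ_X \to \Omega^2_X$. The sheaf $\sQ_X$ is locally free over $\sO^p_X$, so it embeds in its generic stalk when $X$ is connected. On a smooth curve $C$, the Cartier operator induces an isomorphism $\sQ_C \cong \Omega^1_C$.

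\begin{defn}\label{defn:tau}
Let $X$ be smooth and projective. Fix $\xi \in H^0(X, \sQ_X)$ and $\gamma \in H^1(X, \sO_X)$. For a morphism $g \colon C \to X$ from a smooth projective connected curve, we let
\[
\tau(g) = \langle g^*\gamma, \ \Car(g^*\xi) \rangle \in k.
\]
\end{defn}

This is zero when $g$ is constant. If $h \colon C' \to C$ is finite of degree $n$, then $h^*$ acts on $H^1(\Omega^1) = k$ as multiplication by $n$, and so $\tau(g \circ h) = n\tau(g)$. Hence there is a unique homomorphism $\tau$ on the group of one-cycles of $X$ such that $\tau(g_*[C]) = \tau(g)$ for all $g$.

\begin{prop}\label{prop:tau}
The map $\tau$ induces a homomorphism $\tau \colon \CH_1(X)/p \to k$.
\end{prop}
\begin{proof}
Since $pk = 0$, it is enough to show that $\tau(\divv_V(h)) = 0$ for every integral surface $V \subset X$ and every $h \in k(V)^\times$. Choose a smooth projective surface $T$ with a birational morphism to $V$, such that all components of $\divv_T(h)$ are smooth. The push-forward of $\divv_T(h)$ is $\divv_V(h)$. After pulling back $\xi$ and $\gamma$, we may therefore assume that $X = T$.

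The form $df \wedge \dlog a$ is exact for any nonzero rational functions $f$ and $a$. Hence $a \mapsto \Car(\xi \wedge \dlog a)$ is a well-defined homomorphism of sheaves $\sO^\times_T \to \Omega^2_T$. It induces a homomorphism
\[
\kappa \colon \Pic(T) \to H^1(T, \Omega^2_T).
\]
Let $D \subset T$ be a smooth connected curve with local equations $a_i$, and consider the residue sequence
\[
0 \to \Omega^2_T \to \Omega^2_T(\log D) \to \Omega^1_D \to 0.
\]
The Cartier operator preserves $\Omega^2_T(\log D)$ and commutes with the residue. So the forms $\Car(\xi \wedge \dlog a_i)$ are local lifts of $\Car(\xi|_D)$, and their differences form a cocycle representing $\kappa(\sO_T(D))$. Here and in the next two sentences, we ignore signs that depend only on conventions. It follows that $\kappa(\sO_T(D))$ is the image of $\Car(\xi|_D)$ under the boundary map $H^0(D, \Omega^1_D) \to H^1(T, \Omega^2_T)$. This boundary map is Serre dual to the restriction $H^1(T, \sO_T) \to H^1(D, \sO_D)$.

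We thus obtain
\[
\tau([D]) = \pm \langle \gamma, \ \kappa(\sO_T(D)) \rangle,
\]
with a sign independent of $D$. By additivity, $\tau(\divv_T(h)) = \pm\langle \gamma, \kappa(\sO_T)\rangle = 0$.
\end{proof}

\subsection{The key lemma}\label{sec:Key}
Let $B$ be a smooth connected curve, not necessarily proper, and let $Y \to B$ be an elliptic curve over $B$ with nonconstant $j$-invariant. We fix $\xi \in H^0(Y, \sQ_Y)$ and assume that $d\xi \neq 0$.

All but finitely many fibers $Y_b$, for $b \in B(k)$, are ordinary. An ordinary fiber has a nonzero regular form $\omega_b$ fixed by $\Car$, and this form is unique up to $\F_p^\times$. We define $u(b)$ by
\begin{equation}\label{eqn:u}
\Car(\xi|_{Y_b}) = u(b)\, \omega_b,
\end{equation}
and regard it as an element of the orbit set $k/\F_p^\times$.

\begin{lem}\label{lem:derivative}
The map $b \mapsto u(b)$ has finite fibers.
\end{lem}
\begin{proof}
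We may shrink $B$. So we assume that all fibers are ordinary, that $B$ is affine with an \'etale coordinate $t$, and that $\Omega^1_{Y/B}$ has a generator $\omega$.

The relative Cartier operator $\Car_{Y/B}$ takes relative one-forms on $Y$ to relative one-forms on the Frobenius twist $Y^{(p)}$ over $B$. It is $\sO_B$-linear, kills exact forms and commutes with base change. Write $\Car_{Y/B}(\omega) = H\omega^{(p)}$. Then $H$ is a unit on $B$ because the fibers are ordinary. We pass to a connected finite \'etale cover of $B$ on which $H$ has a $(p-1)$-th root, and multiply $\omega$ by this root. This preserves the condition $d\xi \neq 0$. Since $Y \to B$ is proper with connected fibers, we now have
\begin{equation}\label{eqn:three}
\Car_{Y/B}(\omega) = \omega^{(p)}, \qquad \Car_{Y/B}(\xi) = v\,\omega^{(p)}, \qquad d\xi = c\, dt \wedge \omega,
\end{equation}
for some $v, c \in \sO(B)$ with $c \neq 0$. On a closed fiber, $\omega$ is fixed by $\Car$ and $\xi - v(b)\omega$ is locally exact. Hence $u(b) = v(b)^{1/p}$, and it suffices to show that $v$ is nonconstant.

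Choose $x \in k(Y)$ such that $\{t, x\}$ is a separating transcendence basis. The derivations $\partial_t$ and $\partial_x$ commute. Moreover, $\partial_x^p = 0$, and $\partial_x$ kills $k(B)$. Write $\omega = a\,dx$ as a relative form, and represent $\xi$ at the generic point by $e\,dx + w\,dt$. We identify $k(Y^{(p)})$ with the subfield $k(B)\cdot k(Y)^p$ of $k(Y)$. Then $\Car_{Y/B}(f\,dx) = -\partial_x^{p-1}(f)\,(dx)^{(p)}$ for all $f$, and $\omega^{(p)} = a^p (dx)^{(p)}$. The identities \eqref{eqn:three} become
\[
\partial_x^{p-1}a = -a^p, \qquad \partial_x^{p-1}e = -v a^p, \qquad \partial_t e - \partial_x w = c\,a.
\]
Applying $\partial_x^{p-1}$ to the third identity and using the first two, we get $\partial_t(va^p) = c\,a^p$. Therefore $\partial_t v = c \neq 0$.
\end{proof}

\subsection{Graphs of isogenies}\label{sec:Graphs}
We keep the setting of \S~\ref{sec:Key}. Let $E_0$ be an ordinary elliptic curve. Choose a nonzero regular form $\omega_0$ on $E_0$ fixed by $\Car$, and let $\gamma \in H^1(E_0, \sO_{E_0})$ satisfy $\langle \gamma, \omega_0 \rangle = 1$. We let $\Sigma \subset B(k)$ be the set of points $b$ for which there is an isogeny $Y_b \to E_0$ whose degree is a square prime to $p$.

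\begin{cor}\label{cor:values}
We have the following.
\begin{enumerate}
\item The set $\Sigma$ is infinite, and $u$ takes infinitely many values on each infinite subset of $\Sigma$.
\item For every $b \in \Sigma$ and every isogeny $\phi \colon Y_b \to E_0$ of degree prime to $p$, the class of $\langle \phi^*\gamma, \Car(\xi|_{Y_b}) \rangle$ in $k/\F_p^\times$ is $u(b)$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $N$ be a square prime to $p$. The curve $E_0$ has at least $N$ cyclic subgroups of order $N$. For a fixed elliptic curve $E'$, the lattice ${\rm Hom}(E_0, E')$ has rank at most two, since $E_0$ is ordinary. It therefore contains $O(\sqrt{N})$ elements of degree $N$. Letting $N$ grow, we see that the quotients of $E_0$ by these subgroups have infinitely many $j$-invariants. The image of $j \colon B \to \A^1$ is cofinite, so $\Sigma$ is infinite. The rest of (1) follows from Lemma~\ref{lem:derivative}.

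In (2), the form $\phi^*\omega_0$ is nonzero and fixed by $\Car$, so we may take it as $\omega_b$. Then $\langle \phi^*\gamma, \omega_b \rangle = \deg(\phi) \in \F_p^\times$, and the claim follows from \eqref{eqn:u}.
\end{proof}

\section{The special fibers}\label{sec:Surfaces}
The aim of this section is to produce, for each $p$, an elliptic K3 surface over $k$ to which \S~\ref{sec:Key} applies. For odd $p$, we also describe a family of genus three curves covering its fibers.

\subsection{Odd characteristic}\label{sec:Odd}
Assume that $p$ is odd. Choose a supersingular elliptic curve
\[
E \colon \ y^2 = f(x), \qquad f(x) = x(x-1)(x-\lambda).
\]
Let $\omega_1$ and $\omega_2$ be the pull-backs of $dx/y$ under the two projections of $E \times E$. They are killed by $\Car$, and so they are locally exact.

Locally, write $\omega_1 = dh$. The function $h$ is unique up to a $p$-th power, and a $p$-th power times $\omega_2$ is locally exact. The forms $h\omega_2$ therefore glue to a section
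\[
\xi_E \in H^0(E \times E, \sQ_{E \times E}), \qquad d\xi_E = \omega_1 \wedge \omega_2.
\]
For an integer $m$, the function $[m]^*h$ is a local primitive of $m\omega_1$. This gives
\begin{equation}\label{eqn:mult}
[m]^*\xi_E = m^2 \xi_E.
\end{equation}

Let $T$ be the blow-up of $E \times E$ at its sixteen 2-torsion points, and let $\iota$ be the involution of $T$ induced by $[-1]$. Let $\rho \colon T \to S_0 = T/\iota$ be the quotient map to the Kummer surface. It is a tame double cover branched along a smooth divisor, so $(\rho_*\Omega^1_T)^{\iota} = \Omega^1_{S_0}$. Taking $\iota$-invariants is exact, and hence $(\rho_*\sQ_T)^{\iota} = \sQ_{S_0}$. By \eqref{eqn:mult}, the pull-back of $\xi_E$ to $T$ is invariant. It thus descends to a section $\xi \in H^0(S_0, \sQ_{S_0})$ with $d\xi \neq 0$.

Let $(x_1, y_1)$ and $(x_2, y_2)$ be the coordinates on the two factors. The function field of $S_0$ is generated by $x = x_1$, $t = x_2/x_1$ and $w = y_1y_2/x_1$, subject to
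\begin{equation}\label{eqn:quartic}
w^2 = t(x-1)(x-\lambda)(tx-1)(tx-\lambda).
\end{equation}
This defines a genus one curve over $k(t)$ with the rational point $(x, w) = (1, 0)$. A cross-ratio of its four branch points is
\[
\frac{\lambda(t-1)^2}{(t-\lambda)(\lambda t-1)},
\]
so its $j$-invariant is nonconstant. Its relatively minimal model over $\P^1$ has Kodaira dimension zero, hence is minimal, hence is $S_0$. So $t \colon S_0 \to \P^1$ is an elliptic fibration with a section.

For $b \in k$ outside a finite set, let $C_b$ be the smooth projective model of the curve
\[
y_1^2 = f(x), \qquad y_2^2 = f(bx).
\]
It is a Galois cover of the $x$-line with group $G = ({\Z}/2)^2$. Its three intermediate quotients give maps
\[
\pi_0 \colon C_b \to S_{0,b}, \qquad \pi_1, \pi_2 \colon C_b \to E
\]
of degree two. By the construction of $\xi$, we have
\begin{equation}\label{eqn:compatible}
(\pi_1, \pi_2)^*\xi_E = \pi_0^*(\xi|_{S_{0,b}}).
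\end{equation}
Let $J_b$ be the Jacobian of $C_b$. We let
\[
\alpha = \pi_0^* + \pi_1^* + \pi_2^* \colon S_{0,b} \times E \times E \to J_b, \qquad
\beta = (\pi_{0*}, \pi_{1*}, \pi_{2*}) \colon J_b \to S_{0,b} \times E \times E.
\]

\begin{lem}\label{lem:genus-three}
For all but finitely many $b$, the following hold.
\begin{enumerate}
\item The curve $C_b$ has genus three, and the multiplication map
\[
\Sym^2 H^0(C_b, \Omega^1_{C_b}) \to H^0(C_b, (\Omega^1_{C_b})^{\otimes 2})
\]
is bijective.
\item We have $\beta \circ \alpha = 2$, and $\alpha$ pulls back the canonical polarization of $J_b$ to twice the product polarization.
\end{enumerate}
\end{lem}
\begin{proof}
The cover of the $x$-line is branched at $0, \infty, 1, \lambda, 1/b, \lambda/b$, with inertia groups of order two. Its genus is three when these points are distinct. The regular forms $dx/w$, $dx/y_1$ and $dx/y_2$ belong to the three nontrivial characters of $G$, so they form a basis.

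The three products of distinct basis elements again belong to the three nontrivial characters. The three squares are $G$-invariant. After multiplication by $y_1^2y_2^2/(dx)^2$, they become $x^2$, $f(bx)$ and $f(x)$. These polynomials are linearly independent when $b \neq 0, \pm 1$. So the multiplication map is injective. Its source and target both have dimension six, which proves (1).

We have $\pi_{i*}\pi_i^* = 2$. For $i \neq j$, the map $\pi_{i*}\pi_j^*$ factors through the Jacobian of $C_b/G = \P^1$, and so it vanishes. Hence $\beta \circ \alpha = 2$. The assertion about polarizations follows because $\beta$ is the dual of $\alpha$.
\end{proof}

\subsection{Characteristic two}\label{sec:Two}
Assume that $p = 2$. Let $S_0 \to \P^1$ be the relatively minimal elliptic surface given by
\[
y^2 + t^2xy + y = x^3.
\]
Its discriminant is $(t^3+1)^2$, and $j = t^{24}/(t^3+1)^2$. It has fibers of type $I_2$ at the cube roots of unity, a fiber of type $I_{18}$ at infinity, and no other singular fibers. So $S_0$ is a K3 surface.

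Let $g = t^2x + 1$ and consider the rational form
\[
\xi = (t^{-1} + t^{-4}) \dlog g.
\]

\begin{lem}\label{lem:two}
The class of $\xi$ modulo exact forms is a global section of $\sQ_{S_0}$, and $d\xi \neq 0$.
\end{lem}
\begin{proof}
On the generic fiber, the divisor of $g$ is $2P - 2O$, where $P = (t^{-2}, t^{-3})$ and $O$ is the origin. Since these multiplicities are even, $\dlog g$ has no pole along a horizontal curve. The function $g$ is a unit at the generic point of every smooth fiber. So $\dlog g$ has poles only along components of singular fibers, and these poles are simple. The function $t^{-1} + t^{-4}$ vanishes at the cube roots of unity and at infinity. Hence $\xi$ is a regular form away from the fiber $t = 0$.

The form $\eta = t^{-2}\dlog g = dx/(t^2x+1)$ is regular in a neighborhood of that fiber. We have $\xi = t\eta + t^{-4}\dlog g$. The second summand is closed, and its image under $\Car$ is $\eta$. Near any point of the fiber, there is a regular closed form $\eta'$ with $\Car(\eta') = \eta$. Then $t^{-4}\dlog g - \eta'$ is an exact rational form, so $\xi$ is represented near this point by the regular form $t\eta + \eta'$. Since $\sQ_{S_0}$ embeds in its generic stalk, these local sections glue.

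Finally, $d\xi = dt \wedge \eta \neq 0$.
\end{proof}

We summarize the two constructions as follows.

\begin{prop}\label{prop:surface}
For every $p$, there is a K3 surface $S_0$ over $k$ with an elliptic fibration $S_0 \to \P^1$ which has a section and nonconstant $j$-invariant, together with $\xi \in H^0(S_0, \sQ_{S_0})$ such that $d\xi \neq 0$.
\end{prop}

\section{Specialization of cycles}\label{sec:Specialization}
We now show that the curves detected by $\tau$ lift to suitable deformations of the special fiber. We fix $(S_0, \xi)$ as in \S~\ref{sec:Surfaces} and an ordinary elliptic curve $E_0$ over $k$. We apply \S~\ref{sec:Key} and \S~\ref{sec:Graphs} to the union of the smooth fibers of $S_0$, and keep the symbols $u$, $\gamma$ and $\Sigma$.

Let $R$ be a complete discrete valuation ring with residue field $k$. Its fraction field $K$ may have characteristic $p$ or zero. By a finite extension of $R$, we mean its integral closure in a finite extension of $K$. For a flat proper $R$-scheme $\sX$, there is a specialization homomorphism
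\[
\spe \colon \CH_1(\sX_{\ov{K}}) \to \CH_1(\sX_k)
\]
(cf. \cite[\S~20.3]{Fulton}). If $\sC$ is a smooth proper curve over a finite extension of $R$ and $g \colon \sC \to \sX$ is an $R$-morphism, then $\spe$ takes $g_*[\sC_{\ov{K}}]$ to $g_*[\sC_k]$.

\subsection{Products of a K3 surface and an elliptic curve}\label{sec:K3}
Let $W_0$ be the Weierstrass model of $S_0$. It is given by an equation of the form \eqref{eqn:Weierstrass}, and $S_0 \to W_0$ contracts finitely many smooth rational curves to rational double points.

\begin{thm}\label{thm:K3}
Let $\sW \to \P^1_R$ be given by an equation \eqref{eqn:Weierstrass} that lifts the equation of $W_0$. Let $\sE$ be an elliptic curve over $R$ that lifts $E_0$. Then $\CH_1(\sW_{\ov{K}} \times \sE_{\ov{K}})/p$ is infinite.
\end{thm}
\begin{proof}
We pull back $\xi$ and $\gamma$ to $S_0 \times E_0$ and let $\tau$ be the resulting homomorphism of Proposition~\ref{prop:tau}. Let $U$ be the smooth locus of $W_0$, which is also an open subset of $S_0$. The section $\xi$ restricts to zero on every contracted curve, because $\sQ_{\P^1} \cong \Omega^1_{\P^1}$ has no nonzero global section. Thus $\tau$ kills all cycles supported outside $U \times E_0$. By the localization sequence, it factors through $\CH_1(U \times E_0)$. We obtain a homomorphism
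\[
\wt{\tau} \colon \CH_1(\sW_{\ov{K}} \times \sE_{\ov{K}})/p \xrightarrow{\spe} \CH_1(W_0 \times E_0)/p \to \CH_1(U \times E_0)/p \xrightarrow{\tau} k.
\]
By Corollary~\ref{cor:values}(1), it suffices to show that the image of $\wt{\tau}$ contains a representative of $u(b)$ for every $b \in \Sigma$.

Given $b \in \Sigma$, write $S_{0,b} \cong E_0/H$, where $H$ has order prime to $p$. The subgroup $H$ lifts to a finite \'etale subgroup $\sH \subset \sE$. Let $\sE' = \sE/\sH$. It lifts $S_{0,b}$, and it has an isogeny to $\sE$ of degree prime to $p$.

The completed local ring of $\P^1_R$ at $b$ is a power series ring $R[[z]]$, and the $j$-invariant of $\sW$ is an element $j(z)$ of this ring. The reduction of $j(z) - j(\sE')$ in $k[[z]]$ vanishes at $z = 0$. It is nonzero because the $j$-invariant of $S_0$ is nonconstant. By Weierstrass preparation, $j(z) - j(\sE')$ has a root in the maximal ideal of a finite extension $R'$ of $R$. This root gives a point $\wt{b} \in \P^1(R')$ which lifts $b$, and for which the elliptic curves $\sW_{\wt{b}}$ and $\sE'_{R'}$ have the same $j$-invariant.

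After enlarging $R'$, the generic fibers of these two elliptic curves are isomorphic. The isomorphism extends over $R'$ by the N\'eron mapping property. We thus get an isogeny $\sW_{\wt{b}} \to \sE_{R'}$ of degree prime to $p$. Its graph is a curve in $(\sW \times_R \sE)_{R'}$, and it specializes to the graph of an isogeny $S_{0,b} \to E_0$ of the same degree. By Corollary~\ref{cor:values}(2), the value of $\wt{\tau}$ on this cycle represents $u(b)$.
\end{proof}

\subsection{Abelian threefolds}\label{sec:Abelian}
Assume that $p$ is odd, and let $E$ be as in \S~\ref{sec:Odd}. We give $A_0 = E_0 \times E \times E$ the product polarization.

\begin{thm}\label{thm:Abelian}
Let $\sA$ be a principally polarized abelian scheme over $R$ whose polarized special fiber is $A_0$. Then $\CH^2(\sA_{\ov{K}})/p$ is infinite.
\end{thm}
\begin{proof}
We pull back $\gamma$ and $\xi_E$ to $A_0$ and let $\tau \colon \CH_1(A_0)/p \to k$ be the resulting homomorphism. Let $b \in \Sigma$ be a point to which Lemma~\ref{lem:genus-three} applies. This excludes only finitely many points. By Corollary~\ref{cor:values}(1), it suffices to show that the image of $\tau \circ \spe$ contains a representative of $u(b)$.

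Choose an isogeny $\phi \colon S_{0,b} \to E_0$ of degree $m^2$ with $p \nmid m$, and let $\wh{\phi}$ be its dual. Consider
\[
\psi = \alpha \circ (\wh{\phi} \times [m] \times [m]) \colon A_0 \to J_b, \qquad
\psi' = (\phi \times [m] \times [m]) \circ \beta \colon J_b \to A_0.
\]
By Lemma~\ref{lem:genus-three}(2), we have $\psi' \circ \psi = 2m^2$, and $\psi$ pulls back the polarization of $J_b$ to $2m^2$ times that of $A_0$. So $\Ker(\psi)$ is a maximal isotropic subgroup of $A_0[2m^2]$.

Since $2m^2$ is prime to $p$, this subgroup lifts uniquely to a maximal isotropic finite \'etale subgroup $\sH \subset \sA[2m^2]$. Hence $2m^2$ times the polarization of $\sA$ descends to a principal polarization of $\sA' = \sA/\sH$ (cf. \cite[\S~23]{Mumford}). The polarized abelian scheme $\sA'$ is a deformation of $J_b$. Multiplication by $2m^2$ on $\sA$ factors through an isogeny $\sA' \to \sA$, and this isogeny lifts $\psi'$.

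The deformation functors of $C_b$ and of the polarized variety $J_b$ are both formally smooth of relative dimension six over the Witt ring of $k$. The cotangent map of the Torelli morphism between them is the multiplication map of Lemma~\ref{lem:genus-three}(1) (cf. \cite{OS}). So the Torelli morphism is an isomorphism of deformation functors. Formal deformations of projective curves are algebraizable. It follows that $\sA'$, as a deformation of $J_b$, is the Jacobian of a smooth projective curve $\sC$ over $R$ which lifts $C_b$.

The curve $\sC$ has an $R$-point by Hensel's lemma. We compose the associated Abel--Jacobi map with $\sA' \to \sA$. After translating by an $R$-point of $\sA$, we obtain a morphism $g \colon \sC \to \sA$ whose special fiber is
\[
g_k = (\phi \circ \pi_0, \ [m] \circ \pi_1, \ [m] \circ \pi_2) \colon C_b \to A_0.
\]
By \eqref{eqn:mult} and \eqref{eqn:compatible}, we get
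\[
\tau(g_k) = \langle \pi_0^*\phi^*\gamma, \ m^2\pi_0^*\Car(\xi|_{S_{0,b}}) \rangle
= 2m^2 \langle \phi^*\gamma, \ \Car(\xi|_{S_{0,b}}) \rangle.
\]
This represents $u(b)$ by Corollary~\ref{cor:values}(2).
\end{proof}

\section{Cycles on ordinary varieties}\label{sec:Ordinary}
It remains to choose deformations with ordinary generic fiber, and to translate the results of \S~\ref{sec:Specialization} into the statements of \S~\ref{sec:Intro}.

\subsection{Finiteness and rigidity}\label{sec:Finiteness}
The next two lemmas are known. We include their short proofs.

\begin{lem}\label{lem:ordinary}
Let $X$ be an ordinary smooth projective variety over an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item The groups $H^j_\et(X, \Omega^i_{X,\log})$ and $\CH^2(X)[p]$ are finite.
\item If one of the groups $\CH^2(X)/p$, $\Ker(\cl^2_X)$ and $H^3_\nr(X, {\Z}/p(2))$ is infinite, then all three are.
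\end{enumerate}
\end{lem}
\begin{proof}
We use the exact sequence of \'etale sheaves
\[
0 \to \Omega^i_{X,\log} \to Z^i_X \xrightarrow{1 - \Car} \Omega^i_X \to 0.
\]
Since $X$ is ordinary, the inclusion $Z^i_X \subset \Omega^i_X$ induces an isomorphism on cohomology. On a finite-dimensional vector space over an algebraically closed field, the identity minus a $p^{-1}$-linear map is surjective with finite kernel. So $H^j_\et(X, \Omega^i_{X,\log})$ is finite.

There is also an exact sequence of Zariski sheaves
\[
0 \to \sK_{2,X} \xrightarrow{p} \sK_{2,X} \xrightarrow{\dlog} \epsilon_*\Omega^2_{X,\log} \to 0
\]
by \cite{Suslin}, \cite[Thm.~2.1]{BK} and \cite{GS-Gersten}. The Gersten resolution gives $H^2_\zar(X, \sK_{2,X}) = \CH^2(X)$ and $H^3_\zar(X, \sK_{2,X}) = 0$. Hence $H^2_\zar(X, \epsilon_*\Omega^2_{X,\log}) = \CH^2(X)/p$, and $\CH^2(X)[p]$ is a quotient of $H^1_\zar(X, \epsilon_*\Omega^2_{X,\log})$. The Leray spectral sequence for $\epsilon$ now yields the exact sequence
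\begin{multline*}
0 \to H^1_\zar(X, \epsilon_*\Omega^2_{X,\log}) \to H^1_\et(X, \Omega^2_{X,\log}) \to H^3_\nr(X, {\Z}/p(2)) \\
\to \CH^2(X)/p \xrightarrow{\cl^2_X} H^2_\et(X, \Omega^2_{X,\log}).
\end{multline*}
The remaining assertions follow from it.
\end{proof}

\begin{lem}[cf. \cite{Lecomte}]\label{lem:rigidity}
Let $L \subset L'$ be algebraically closed fields and let $X$ be a smooth projective variety over $L$. Then $\CH^i(X)/p \to \CH^i(X_{L'})/p$ is bijective.
\end{lem}
\begin{proof}
Cycles and rational equivalences over $L'$ spread out over a smooth connected $L$-variety. Restricting to an $L$-point of this variety proves injectivity. It also shows that every cycle on $X_{L'}$ is algebraically equivalent to a cycle defined over $L$. The group of algebraically trivial classes is divisible, because it is generated by images of the $L'$-points of Jacobians. This proves surjectivity.
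\end{proof}

\subsection{The main results}\label{sec:Proofs}
In the next two proofs, we take $R = k[[s]]$. Its maximal ideal contains infinitely many elements that are algebraically independent over $k$. So if $M$ is a smooth connected $k$-variety, every point of $M(k)$ lifts to an $R$-point which sends the generic point of ${\rm Spec}(R)$ to the generic point of $M$.

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}]
Let $M$ be the affine space over $k$ of all equations \eqref{eqn:Weierstrass}. We claim that the surfaces $W$ which are smooth and ordinary form a nonempty open subset $M^\circ \subset M$.

Every $W$ is smooth along its zero section. At a given point of either of the two affine $(t,x,y)$-charts, the equation and its three partial derivatives impose four independent affine-linear conditions on $M$. One sees this by varying the values of $a_3$, $a_4$, $a_6$ and $da_6/dt$ at that point. Since the charts have dimension three, a general $W$ is smooth, and it is then a K3 surface.

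The spaces $H^2(W, \sO_W) = H^1(\P^1, \sO(-2))$ form a line bundle on $M$. So the locus where Frobenius is nonzero on them is open. We check that it is nonempty.

If $p$ is odd, we take the Weierstrass model of the fibration \eqref{eqn:quartic}, with $\lambda$ now chosen so that $E$ is ordinary. This model has rational singularities and is birational to the Kummer surface of $E \times E$. Its $H^2(\sO)$ is therefore $H^1(E, \sO_E)^{\otimes 2}$, on which Frobenius is nonzero.

If $p = 2$, let $W$ be smooth with affine equation $F = 0$. Its regular two-form $\omega$ is the residue of $F^{-1}dt \wedge dx \wedge dy$, and
\[
\Car(F^{-1}dt \wedge dx \wedge dy) = F^{-1}\Car(F\,dt \wedge dx \wedge dy).
\]
The only monomial of $F$ whose three exponents are all odd is $txy$. Thus $\Car(\omega) = a^{1/2}\omega$, where $a$ is the coefficient of $t$ in $a_1(t)$. This is nonzero for general $W$, and the claim is proved.

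Choose a line in $M$ which passes through $W_0$ and meets $M^\circ$, and a coordinate $s$ on it which vanishes at $W_0$. This gives a lift $\sW$ of $W_0$ to $R$. Its generic fiber comes from an ordinary Weierstrass K3 surface $S$ over $k(s)$. We apply Theorem~\ref{thm:K3} with $\sE = (E_0)_R$, and then Lemma~\ref{lem:rigidity}. It follows that $\CH^2(S \times E_0)/p$ is infinite over $\ov{k(s)} = \ov{\F_p(s)}$.

For the generic surface, we argue in the same way with a lift of $W_0$ to $R$ which dominates $M$. In both cases $S \times E_0$ is ordinary, and Lemma~\ref{lem:ordinary} gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}]
The moduli stack of principally polarized abelian threefolds over $k$ is smooth and irreducible, and its generic point is ordinary. After adding a level structure of order prime to $p$, we can lift $A_0$ to a polarized abelian scheme $\sA$ over $R$ which dominates this stack. This is the lift we use for (1).

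For (2), let $\sE_1$ be the elliptic curve $y^2 = x(x-1)(x - \lambda - s)$ over $R$. It lifts the supersingular curve $E$, and its $j$-invariant is transcendental. Hence its generic fiber is ordinary, and becomes isomorphic to $E_1$ over a suitable common algebraically closed extension of the two base fields over $k$. We take $\sA = (E_0)_R \times \sE_1 \times \sE_1$ with the product polarization.

In both cases, the result follows from Theorem~\ref{thm:Abelian} and Lemmas~\ref{lem:rigidity} and~\ref{lem:ordinary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main-3}]
Let $X$ be a threefold as in Theorem~\ref{thm:Main-1}, defined over an algebraically closed field $L$.

For (1), take $Y = X \times \P^{d-3}$. The group $\CH^2(X)/p$ is a direct summand of $\CH^i(Y)/p$ for $2 \le i \le d-1$, and the target of $\cl^i_Y$ is finite by Lemma~\ref{lem:ordinary}.

For (2), let $E'$ be the Tate curve over $L((q))$, and let $L'$ be an algebraic closure of this field. The point $P = q^{1/p}$ of $E'(L')$ has order $p$. So $E'$ is ordinary, and so is $Y = X_{L'} \times E'_{L'}$. Consider the homomorphism
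\[
\theta \colon \CH^2(X)/p \to \CH^3(Y)[p], \qquad z \mapsto z \times ([P] - [O]).
\]
Since $\CH^2(X)[p]$ is finite, the torsion subgroup of $\CH^2(X)$ has finite image in $\CH^2(X)/p$. It suffices to show that this image contains $\Ker(\theta)$.

Suppose that $\theta(z) = 0$. Then $z \times ([P] - [O])$ already vanishes over a finite extension $F$ of $L((q^{1/p}))$. Let $n$ be the normalized valuation of $q$ in $F$. It is divisible by $p$, and we may assume that $n \ge 3$. The special fiber of the minimal regular model $\sT$ of $E'_F$ is a cycle of projective lines $D_i$, with $i \in {\Z}/n$. We number them so that the closure of $O$ meets $D_0$ and the closure of $P$ meets $D_{n/p}$.

For $c \in \CH^3(X \times_L \sT)$, let $c_i \in \CH^2(X)$ be the push-forward to $X$ of the restriction of $c$ to the Cartier divisor $X \times D_i$. We set
\[
\delta(c) = \sum_{i \in {\Z}/n} i\, c_i \ \in \ \CH^2(X)/n.
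\]
A class supported on $X \times D_j$ has the form $z' \times D_j + z'' \times [{\rm pt}]$, with $z' \in \CH^2(X)$ and $z'' \in \CH^1(X)$. For such a class, $c_i = (D_i \cdot D_j)z'$. Hence $\delta(c) = ((j-1) - 2j + (j+1))z' = 0$. By the localization sequence, $\delta$ factors through $\CH^3(X \times_L E'_F)$.

The value of $\delta$ on $z \times ([P] - [O])$ is $(n/p)z$. So $(n/p)z \in n\CH^2(X)$. This means that $z$ is congruent to a torsion class modulo $p$, as required.
\end{proof}

\end{document}
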